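\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BG}{\mathrm{BS}\Gamma_2}
\newcommand{\FG}{\overline{\mathrm{B}\Gamma}_2}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ep}{\epsilon}

\title{On the second MMM-class of flat surface bundles}
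\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the second Miller--Morita--Mumford class is rationally nonzero for flat surface bundles, which answers a question of Kotschick and Morita. We also show that $\CP^3$ has a smooth foliation of codimension $2$ whose normal Euler class has nonzero cube. Both results follow from a calculation of the first nonzero homotopy group of the Haefliger space $\FG$: it is $\pi_5$, and the two Godbillon--Vey classes identify it with $\bR^2$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Morita \cite{Mor87} deduced from Bott's vanishing theorem that the MMM-classes $\kappa_i$ with $i\geq 3$ are rationally zero on flat surface bundles. Kotschick and Morita \cite{KM05} showed that $\kappa_1$ is not, and asked about the remaining class $\kappa_2$. Nariman's Madsen--Weiss theorems for flat bundles, with smooth holonomy in \cite{Nar17} and area preserving holonomy in \cite{Nar16}, turn such questions into questions about Haefliger's classifying spaces. In particular, $\kappa_2$ is stably nonzero if and only if $e^3\neq 0$ for the normal bundle of some foliation of codimension $2$ \cite[Theorem 0.13]{Nar17}. Whether such a foliation exists is \cite[Problem 15.4]{Hur03}; see also \cite{Hur23}. We settle both questions for smooth holonomy. The area preserving version raised in \cite{Nar16} remains open.

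Diffeomorphisms and foliations are $C^\infty$, diffeomorphisms preserve orientation, and homology is integral unless stated otherwise.

\subsection{The Haefliger space in codimension two}
Let $\BG$ classify transversely oriented Haefliger structures of codimension $2$, and let $\FG$ be the homotopy fiber of the normal bundle map $\nu\colon \BG\to \mathrm{BSO}(2)$. The Godbillon--Vey classes $h_1c_1^2$ and $h_1c_2$ in $H^5(\BG;\bR)$ give a homomorphism
\[
\gv\colon H_5(\BG)\to\bR^2,
\]
which is surjective by a theorem of Rasmussen \cite{Ras80}. Thurston \cite{Thu74a} proved that $\FG$ is $3$-connected.

\begin{thm}\label{main}
The space $\FG$ is $4$-connected, and $\gv\colon\pi_5(\FG)\to\bR^2$ is an isomorphism. Equivalently,
\[
H_2(\Diff_c^\delta(\bR^2))=0,\qquad \gv\colon H_3(\Diff_c^\delta(\bR^2))\xrightarrow{\ \cong\ }\bR^2 .
\]
\end{thm}

The connectivity statement is what the Haefliger--Thurston conjecture predicts in codimension $2$ (see \cite{Nar22}), and we obtain it along the way. It does not decide the question about $e^3$. For that we need the injectivity of $\gv$, which lies one degree further.

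\begin{thm}\label{euler}
The map $\nu$ has a section over $\CP^3\subset\mathrm{BSO}(2)$. Hence $e^3\neq0$ in $H^6(\BG;\bQ)$, and every transversely oriented plane field of codimension $2$ on a closed $6$-manifold is homotopic to a foliation.
\end{thm}

For example, the holomorphic contact distribution on $\CP^3$ has normal bundle $\mathcal O(2)$. It is therefore homotopic to a smooth foliation with $e^3=8$.

\subsection{Characteristic classes of flat surface bundles}

\begin{thm}\label{surfaces}
Let $\Sigma$ be a closed connected oriented surface. The map
\[
H_k(\BDiff^\delta(\Sigma))\to H_k(\BDiff(\Sigma))
\]
is bijective for $k\leq2$ and surjective for $k\leq 4$, and
\[
H_3(\BDiff^\delta(\Sigma))\cong H_3(\BDiff(\Sigma))\oplus\bR^2 .
\]
\end{thm}

So every oriented surface bundle over a closed oriented $4$-manifold is bordant to a flat one. In particular, $\kappa_2$ is nonzero in $H^4(\BDiff^\delta(\Sigma);\bQ)$ whenever it is rationally nonzero for the mapping class group, for instance when the genus is at least $7$. There are also flat $S^2$-bundles with $p_1\neq0$ rationally. In the stable range we can now list all relations among the MMM-classes.

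\begin{cor}\label{stable}
In degrees at most $(2g(\Sigma)-2)/3$, the kernel of
\[
\bQ[\kappa_1,\kappa_2,\dots]\to H^*(\BDiff^\delta(\Sigma);\bQ)
\]
is the ideal generated by the $\kappa_i$ with $i\geq3$.
\end{cor}

\subsection{The method}
Diffeomorphisms of size $\ep$, taken modulo those of size $\ep^M$, form a nilpotent group, whose homology is that of its Lie algebra. Using Gelfand--Fuks theory in this quotient, we replace a small cycle with $\gv=0$ by a much smaller one, with few additional simplices. Repeating this exhibits the cycle as the boundary of a rapidly convergent infinite chain. We then turn the infinite chain into a finite one by placing its simplices in disjoint boxes. In degree $3$ there is an error term, because larger diffeomorphisms act on the second homology of smaller ones. We remove it by writing the larger ones as products of shears, each conjugate to its own square root.

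Several ingredients come from earlier work. Subdivision and infinite repetition are the basis of Tsuboi's acyclicity theorems in low regularity \cite{Tsu85,Tsu89}. Lemma \ref{perfect} is a quantitative form of the fixed point argument of Mather and Epstein \cite{Mat74,Eps84}. The iteration is of Nash--Moser type \cite{Ham82}. The combination of infinite sums with a nilpotent comparison is modelled on the work of Corti\~nas and Thom on the $K$-theory of operator ideals \cite{CT08}.

\subsection*{Outline}
Section \ref{small} contains the background and two quantitative filling lemmas. Section \ref{sums} treats infinite chains. Section \ref{reduce} makes a cycle smaller, and Section \ref{iterate} iterates this to prove Theorem \ref{main}. The remaining results are deduced in Section \ref{classes}.

\section{Small chains}\label{small}

From now on $G$ is the discrete group $\Diff_c(\bR^2)$, and $Q(\rho)=[-\rho,\rho]^2$. We write $\|u\|_r$ for the $C^r$-norm, and $\|g\|_r=\|u\|_r$ when $g=\id+u$. We use the interpolation inequality
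\begin{equation}\label{interp}
\|u\|_r\leq C_s\|u\|_0^{1-r/s}\|u\|_s^{r/s}\qquad(r\leq s)
\end{equation}
and the estimate
\begin{equation}\label{tame}
\|g_1^{\pm1}\cdots g_L^{\pm1}\|_r\leq C_r\sum\|g_l\|_r\qquad\text{if }\sum\|g_l\|_1\leq\tfrac12 .
\end{equation}
Here $C_r$ is independent of $L$, as one sees by iterating the chain rule estimate $\|fg\|_r\leq(1+C_r\|g\|_1)\|f\|_r+C_r\|g\|_r$. Also $\|\phi g\phi^{-1}\|_r\leq C_r\|g\|_r$ when $\|g\|_1\le\frac12$ and the derivatives of $\phi^{\pm1}$ satisfy fixed bounds.

For a group $H$, let $C_*(H)$ be its normalized bar complex with degree zero omitted. The \emph{length} $|c|$ of a chain is the sum of the absolute values of its coefficients. For a chain $c$ of $G$, let $\|c\|_r$ be the largest norm of an entry of one of its simplices. Its support is the union of the supports of these entries, and $gc$ denotes its conjugate by $g$. The \emph{prism}
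\[
P(g,[g_1|\cdots|g_p])=\sum_{l=0}^p(-1)^{l+1}[gg_1g^{-1}|\cdots|gg_lg^{-1}|g|g_{l+1}|\cdots|g_p]
\]
satisfies $\partial P(g,c)+P(g,\partial c)=gc-c$. For a $2$-cycle $m$, the chain
\begin{equation}\label{additive}
P(gh,m)-P(h,m)-P(g,hm)
\end{equation}
bounds a chain of length at most $6|m|$, namely the product of a triangle with $m$. The entries of that chain are $g$, $h$ and entries of $m$, $hm$, $ghm$.

\subsection{Recollection from Mather--Thurston and Gelfand--Fuks theory}\label{recall}
With its usual topology $G$ is contractible \cite{Sma59}. So the Mather--Thurston theorem \cite{Thu74a,Mat11} gives a homology isomorphism $\mathrm BG\to\Omega^2\FG$. Its adjoint induces
\begin{equation}\label{MT}
H_k(G)\to H_{k+2}(\FG).
\end{equation}
By the Hurewicz theorem this is an isomorphism for $k=2$, and also for $k=3$ if $H_2(G)=0$. This gives the equivalence in Theorem \ref{main}.

Let $\bT=\bR\mathbb P^1\times\bR\mathbb P^1\supset\bR^2$, and let $\widehat G$ be the stabilizer of $(\infty,\infty)$ in $\Diff_0(\bT)$, made discrete. With its usual topology it is contractible \cite{EE69}. So its universal flat $\bT$-bundle is a product, and the foliation on it has a framed normal bundle. Hence \eqref{MT} factors through $H_k(\widehat G)$.

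For a surface $U$, let $\cV_*(U)$ be the completed Chevalley--Eilenberg complex, in positive degrees, of the compactly supported vector fields on $U$. Thus $\cV_q(U)$ consists of antisymmetric compactly supported smooth tensors on $U^q$. We say that such a tensor is supported in $F$ if its support lies in $F^q$.

The continuous cohomology of the Lie algebra of vector fields on a $2$-torus is finite dimensional in each degree. It vanishes in degrees $1$ and $2$, and in degree $3$ the fiber integrals of $h_1c_1^2$ and $h_1c_2$ form a basis \cite{Hae76,BS77,Fuk86}. Finite dimensionality implies that the differentials have closed range. So by duality,
\begin{equation}\label{GF}
H_1(\cV(\bT))=H_2(\cV(\bT))=0,\qquad \gv\colon H_3(\cV(\bT))\xrightarrow{\ \cong\ }\bR^2 .
\end{equation}
In flat coordinates $\gv$ is the integral of a trilinear differential expression with constant coefficients, so it is also defined on $\cV_3(\bR^2)$.

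A $C^1$-small simplex $\sigma=[g_1|\cdots|g_p]$ spans a straight simplex of diffeomorphisms $f_t=\sum_{l=0}^p t_l\,g_{l+1}\cdots g_p$. Put
\begin{equation}\label{I}
I(\sigma)=\int_{\Delta^p}\bigwedge_{l=1}^p\bigl(\partial_{t_l}f_t\circ f_t^{-1}\bigr)\,dt\ \in\cV_p(\bR^2).
\end{equation}
With the usual signs, $I$ is a chain map by Stokes' theorem and the Maurer--Cartan equation. So $\gv(\sigma):=\gv(I(\sigma))$ is a cocycle on small $3$-simplices, and on a small cycle it computes the Godbillon--Vey numbers. For some $r_1$ it is Lipschitz in the $C^{r_1}$-norm near the identity. Since it vanishes on degenerate simplices,
\begin{equation}\label{gvprism}
|\gv(P(g,m))|\leq C\,|m|\,\|m\|_{r_1}
\end{equation}
when $g$ and the $2$-chain $m$ are $C^{r_1}$-small.

Every class in $H_k(G)$ has representatives supported in $Q(1)$ that are arbitrarily small in any given $C^r$-norm. To see this, use contractibility to span the simplices of a cycle by smooth simplices, compatibly with faces and right translations. Then conjugate the supports into $Q(1)$, subdivide finely, and take vertices.

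\subsection{Small commutators}
Call a smooth vector field $Y=\chi\partial_x$ on $\bR$ \emph{compressible} if $\chi$ is positive on a bounded open interval, zero outside it, and equal to $s^2\exp(-1/s-e^{1/s})$ at small distance $s$ from its ends. The coordinate $\xi=\int dx/\chi$ identifies the interval with $\bR$, and near the ends it is $\pm\exp(e^{1/s})$ up to a constant. So $\xi Y$ extends smoothly by zero, and its flow contains a compactly supported $\phi$ with $\phi_*Y=Y/2$. This construction is due to Muller and Tsuboi (see \cite{Tsu84}).

The point of the next lemma is that no derivatives are lost.

\begin{lem}\label{perfect}
There are constants $r_0,\ell,\delta_0,C_r$ with the following property. Let $0<\eta\leq1$ and $0<\delta\leq\delta_0$, and let $g\in G$ satisfy $\|g\|_{r_0}\leq\eta\delta$. Then $g$ is a product of $\ell$ commutators of elements $a$ that are supported within distance $\ell\eta$ of the support of $g$ and satisfy
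\[
\|a\|_r\leq C_r\bigl(\delta^{1/2}\eta^{-r}+\delta^{-1/2}\|g\|_r\bigr)\quad\text{for all }r .
\]
\end{lem}

\begin{proof}
After a dilation we may assume $\eta=1$. A partition of unity $(\psi_j)$ fragments $g=\id+u$ into the factors $g_{j-1}^{-1}g_j$, where $g_j=\id+(\psi_1+\dots+\psi_j)u$. Using a periodic partition, we reduce to the case where $g$ is supported in a union of far apart translates of $Q(1)$. These can be treated simultaneously, so we assume that $g$ is supported in $Q(1)$.

Choose a compressible field $\chi\partial_x$ with support $[-1,1]$ such that the integer translates of $\chi$ sum to $1$. Put $\psi(x,y)=\chi(x)\chi(y)$ and
\[
c(v)=\exp(v_1\psi\partial_x)\exp(v_2\psi\partial_y),\qquad v\in\bR^2 .
\]
Let $L\geq4$, and let $h=\id+u$ be small and supported in $Q(1)$. Conjugate $h$ by the dilation of ratio $L$ and fragment the result using the translates of $\psi$. Translate all the factors back to $Q(1)$, and call their product $\Psi(h)$. The linearization of $\Psi$ at the identity is
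\[
u\mapsto\psi(p)\sum_{j\in\bZ^2}Lu\bigl((p+j)/L\bigr).
\]
The periodic sum has mean $L^3\int u$, and its fourth derivative is at most $CL^{-1}\|u\|_4$. So we can fix $L$ such that the linearization of $\Phi(h)=c(-L^3\int u)\Psi(h)$ has norm at most $1/4$ on $C^4$. For $C^5$-small $g$ and $h$ we then have
\[
\|g\Phi(h)\|_4\leq\|g\|_4+\tfrac14\|h\|_4+C(\|g\|_5+\|h\|_5)^2 .
\]

The dilation multiplies $D^rh$ by $L^{1-r}$, and it is followed by a fixed number of cut-offs, compositions and inversions. So, below a $C^4$-threshold independent of $r$, the chain rule gives for $r\geq5$
\[
\|D^r(g\Phi(h))\|_0\leq C(2/L)^r\|D^rh\|_0+C_r(\|g\|_r+\|h\|_{r-1}),
\]
with $C$ independent of $r$. The products of intermediate derivatives are estimated here by interpolating between $C^2$ and $C^{r-1}$. By \eqref{interp} there are $r_0\geq5$ and constants $A_r$ such that
\[
\|g\Phi(h)\|_r\leq\tfrac12\|h\|_r+A_r(\|g\|_r+\|h\|_0)\qquad(r\geq r_0).
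\]
Consider the set of $h$ supported in $Q(1)$ with $\|h\|_4\leq2\delta$ and $\|h\|_r\leq2A_r(\|g\|_r+2\delta)$ for all $r\geq r_0$. It is convex and compact in $C^\infty$. If $\delta_0$ is small, $h\mapsto g\Phi(h)$ preserves it. The Schauder--Tychonoff theorem gives a fixed point, so $g=h\Psi(h)^{-1}c(v)^{-1}$ with $|v|\leq C\delta$.

Write $\sim$ for equality up to a bounded number of commutators of the kind allowed in the statement. Suppose that $\|a\|_r\leq C_r(\|g\|_r+\delta)$ for all $r$, and that $b^t$ is a fixed compactly supported flow. We claim that $a\sim b^1ab^{-1}$. Put $K=\lceil\delta^{-1/2}\rceil$, $a_j=b^{j/K}ab^{-j/K}$ and $a'=a_0\cdots a_{K-1}$. By \eqref{tame}, both $a'$ and $b^{1/K}$ satisfy the required estimate. The identity $a'a_K=a_0\,b^{1/K}a'b^{-1/K}$ proves the claim.

Applying the claim to cut-off dilations and translations gives $h\sim\Psi(h)$. By compressibility, each factor of $c(v)$ is conjugate to its square by an element of a fixed compactly supported flow, so $c(v)\sim\id$. Hence $g\sim\id$.
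\end{proof}

\subsection{Filling Lie algebra cycles}

\begin{lem}\label{lie}
There is a constant $C$, and for every sequence $(b_r)$ a sequence $(b_r')$, with the following property. Let $1\le k\leq3$ and $R\geq1$. Let $\omega\in\cV_k(\bR^2)$ be a cycle supported in $Q(R)$ with $\|\omega\|_r\leq b_r$ for all $r$, and with $\gv(\omega)=0$ if $k=3$. Then $\omega=\partial\omega'$, where $\omega'$ is supported in $Q(R+C)$ and $\|\omega'\|_r\leq b_r'R^C$ for all $r$.

Moreover, there are $3$-cycles $\zeta_1,\zeta_2$ supported in $Q(1)$ whose images under $\gv$ form a basis of $\bR^2$.
\end{lem}

\begin{proof}
Isotopies act trivially on homology by Cartan's formula. So $H_q(\cV(U))$ is the same group $\mathcal H_q$ for all open squares $U$. We first show by induction on $k\leq3$ that $\mathcal H_k$ agrees with the homology for a torus. By \eqref{GF}, we may assume that $\mathcal H_q=0$ for $q<k$.

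A \emph{cluster} is a finite union of open squares with disjoint closures. For $q<k$, Baire's theorem shows that the $q$-cycles with a given compact support in a square all bound within one larger compact set. Surjections of Fr\'echet spaces stay surjective after completed tensor product. Hence the mixed terms in the complex of a cluster have no homology in degrees at most $k$. So a cluster has no homology below degree $k$, and its $H_k$ is a sum of copies of $\mathcal H_k$. Adding the components assigns to each $k$-cycle on a cluster a class in $\mathcal H_k$, which is unchanged if the cluster is enlarged.

Work in the plane or in a large square torus, with the partition of unity given by the translates of $\psi$. Symmetrized products of these functions split a $q$-chain as $\omega=\sum_j\omega_j$, where $j$ runs over $q$-tuples of lattice points. Any bounded neighborhood of the points of $j$ lies in a cluster of at most $q$ lattice squares of bounded size. Put $h_0=0$, and for $q<k$ put
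\[
h_q\omega=\sum_jF_j(\omega_j-h_{q-1}\partial\omega_j),
\]
where $F_j$ is a linear right inverse of $\partial$ on the cycles of such a cluster. Then $\partial h_q+h_{q-1}\partial=1$, and $h_q$ enlarges supports by a bounded amount.

For a $k$-chain $\omega$, let $c(\omega)\in\mathcal H_k$ be the sum of the classes of the cycles $z_j=\omega_j-h_{k-1}\partial\omega_j$. If $\omega$ is a cycle, then $\omega=\sum z_j$. So a cycle on a cluster of bounded size is sent by $c$ to its own class. Every boundary is a sum of boundaries on such clusters, so $c$ vanishes on boundaries. On the torus, $c$ is therefore inverse to the natural map from $\mathcal H_k$. This completes the induction and provides $\zeta_1,\zeta_2$.

Now let $\omega$ be as in the statement. Up to translating their squares, only finitely many clusters occur. Each cycle to which an $F_j$ is applied comes from $\omega$ by boundedly many cut-offs, differentials and applications of maps $F_j$ of lower degree. Inductively, these cycles lie in bounded sets, depending only on $(b_r)$, of finitely many nuclear Fr\'echet spaces of cycles. A continuous map from a Banach space to a nuclear Fr\'echet space lifts through every surjection of Fr\'echet spaces \cite[Chapters 43 and 50]{Tre67}. So $F_j$ can be chosen bounded on these sets.

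Thus $\omega$ is a sum of $O(R^{2k})$ cycles $z_j$ taken from fixed bounded sets. If $k=3$, subtract from $z_j$, in each square of its cluster, the combination of translates of $\zeta_1,\zeta_2$ with the same $\gv$. The resulting cycles have uniformly bounded fillings, by the same lifting property. Finally, Cartan's formula moves all the translates to the origin by chains of norm $O(R)$. There they cancel, because $\gv(\omega)=0$.
\end{proof}

\section{Summing infinitely many simplices}\label{sums}

\begin{defn}
A \emph{rapid chain} is a finite or infinite sum $\sum_j\pm\sigma_j$ of nondegenerate simplices of $G$, supported in a common compact set, such that $\sum_j\|\sigma_j\|_r^t<\infty$ for all $r$ and all $t>0$.
\end{defn}

Each simplex occurs only finitely often in such a sum, and rapid chains form a complex. If the $\sigma_j$ are ordered by decreasing $C^0$-norm, then \eqref{interp} gives $\|\sigma_j\|_r=O(j^{-s})$ for all $r$ and $s$.

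\begin{prop}\label{summation}
Let $k\leq3$, and let $z$ be a finite $k$-cycle of $G$. Suppose that
\[
z=\partial W+\sum_{l}(1-\phi_l)Z_l,
\]
where the sum is finite, $W$ is a rapid chain, the $Z_l$ are rapid cycles, and each $\phi_l$ has the form $\phi\times\id$ or $\id\times\phi$ with $\phi\in\Diff_c(\bR)$. Then $z$ vanishes in $H_k(\widehat G)$.
\end{prop}

Fix a large open square $U$, centered at $0$, that contains all the supports and is preserved by the $\phi_l$. Put $G_U=\Diff_c(U)$.

\subsection{Placing simplices in boxes}
Let $\alpha_1,\alpha_2,\dots$ be the square roots of the primes. Let $\Lambda$ be the group of affine maps of $\bR$ generated by $x\mapsto2x$ and the translations by $1,\alpha_1,\alpha_2,\dots$. Then $\Lambda^2\subset\widehat G$. For $\lambda\in\Lambda^2$, let $|\lambda|$ be the largest absolute value of a coefficient of $\lambda^{\pm1}$.

For $J\subset\Lambda^2$, let $G(J)$ be the group of collections $(g_\lambda)_{\lambda\in J}$ with a common compact support in $U$ such that $\sum|\lambda|^s\|g_\lambda\|_r^t<\infty$ for all $r,s$ and all $t>0$. This group is perfect. Indeed, Lemma \ref{perfect} applies to all but finitely many nontrivial $g_\lambda$, with $\eta$ fixed and $\delta=\|g_\lambda\|_{r_0}/\eta$. The resulting collections lie in $G(J)$, since $\|g_\lambda\|_r\leq C_r\|g_\lambda\|_0^{3/4}$ by \eqref{interp}. For the remaining $\lambda$ we use the perfectness of $G_U$ \cite{Thu74a}.

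Call $J$ \emph{separated} if the boxes $\lambda U$, $\lambda\in J$, are disjoint. In that case $(g_\lambda)\mapsto\prod\lambda g_\lambda\lambda^{-1}$ is a homomorphism $G(J)\to\widehat G$. The product is smooth on $\bT$ because the $C^r(\bT)$-norm of a factor is at most $\|g_\lambda\|_r$ times a polynomial in $|\lambda|$.

Let $\mathcal K\subset C_*(G(\Lambda^2))$ be the sum of the $C_*(G(J))$ over all separated $J$. Let $\mathcal L$ be its image in $\prod_\lambda C_*(G_U)$. The group $\Lambda^2$ acts on both by left multiplication of the indices.

\begin{lem}\label{boxes}
The kernel of $\mathcal K\to\mathcal L$ has no homology in degrees at most $3$.
\end{lem}

\begin{proof}
Consider finite collections $J_1,\dots,J_m$ of pairwise disjoint separated sets, directed by enlargement and refinement. For each collection, form the sum of the complexes $C_*(\prod_{a\in S}G(J_a))$ over those $S$ for which $\bigcup_{a\in S}J_a$ is separated. The colimit of these sums is $\mathcal K$.

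The colimit of the complexes $\bigoplus_aC_*(G(J_a))$ is $\mathcal L$. To see injectivity, suppose that a finite combination of simplices vanishes at every $\lambda$. It then vanishes after we partition the indices according to which of its simplices coincide or are degenerate.

For each collection, the Eilenberg--Zilber theorem identifies the kernel, up to homotopy, with the sum of the complexes $\bigotimes_{a\in S}C_*(G(J_a))$ with $|S|\geq2$. Since the groups are perfect, these have no homology below degree $4$.
\end{proof}

The map $\mathcal K\to C_*(\widehat G)$ is equivariant when $\Lambda^2$ acts on $\widehat G$ by conjugation. For $k\leq3$ we thus obtain
\begin{equation}\label{realize}
H_k(\Lambda^2;\mathcal L)\cong H_k(\Lambda^2;\mathcal K)\to H_k(\Lambda^2\ltimes\widehat G)\to H_k(\widehat G).
\end{equation}
The same construction applies, compatibly, to $\Lambda\times1$ and to $1\times\Lambda$.

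\subsection{Spreading out a chain}
An element of $\mathcal L$ has boundedly many simplices in each box. We now use the many translations in $\Lambda$ to spread out long chains.

The mapping torus of the doubling map on the infinite dimensional torus is a classifying space for $\Lambda$. Its universal cover $E$ has vertex set $\Lambda$, with edges given by left multiplication by the generators. For $m\geq0$, the vertices
\[
x\mapsto2^{-m}x+n_0+\sum_{l\geq1}n_l\alpha_l\qquad(n_l\in\bZ)
\]
span a cubical complex $\bR\times\bR^\infty$, which we call the $m$-th \emph{sheet}. Sheet $m+1$ is joined to sheet $m$ by the mapping cylinder of $n\mapsto2n$.

Let $\Omega\subset E$ be the following subcomplex. In sheet $0$ take the slab $0\le n_0\leq2$, and in sheet $m\geq1$ take the slab $2^{m-1}\leq n_0\leq2^{m+1}$. Add the cylinders joining $\{n_0=2^m\}$ in sheet $m+1$ to $\{n_0=2^{m+1}\}$ in sheet $m$. Forgetting $n_1,n_2,\dots$ projects $\Omega$ onto a ray. Number the vertices of the ray by $i=0,1,\dots$, so that vertex $i$ lies in a sheet with $2^m$ comparable to $i+1$. Over each cell of the ray lies a copy of the cubical complex $\bR^\infty$.

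Fix a nondecreasing sequence $N_i\geq2$ with $N_{i+1}\leq2N_i$ and $N_i=i^{o(1)}$. A vertex of $\Omega$ over $i$ is \emph{$d$-admissible} if $n_l=0$ for $l>d$ and $|n_l|\leq N_i^d$ for $1\leq l\leq d$.

By Liouville's inequality, distinct $d$-admissible vertices of sheet $m$ have translation parts at distance at least $2^{-o(m)}$. Their linear part is $2^{-m}$, so for large $m$ they send a fixed bounded interval to disjoint intervals. These intervals lie in $[2^{m-2},2^{m+2}]$. Sorting the sheets modulo $5$, we conclude that the pairs of $d$-admissible vertices form a finite union of separated sets.

The space $\Omega\times\Omega$ lies over a quadrant. The \emph{level} $i$ of a cell is the larger of its two coordinates in the quadrant. We consider infinite cellular chains with coefficients in $C_*(G_U)$. The coefficients are required to have a common compact support in $U$, and norm $\|\cdot\|_r=O(i^{-s})$ at level $i$, for all $r$ and $s$. Define two complexes of such chains.
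\begin{itemize}
\item $\mathcal B$ consists of chains on $\Omega\times\Omega$ for which, for some $d$, every coefficient has length at most $d$ and only cells with $d$-admissible vertices occur.
\item $\cP$ consists of chains on the quadrant for which, for some $d$, the coefficients at level $i$ have length at most $N_i^d$.
\end{itemize}
By the previous paragraph, $\mathcal B$ is a subcomplex of $C^{\mathrm{cell}}_*(E\times E)\otimes_{\Lambda^2}\mathcal L$.

\begin{lem}\label{spread}
The projection $\mathcal B\to\cP$ is a quasi-isomorphism. The same holds for chains on $\Omega\times\{1\}$ or $\{1\}\times\Omega$ and on the corresponding axis of the quadrant.
\end{lem}

\begin{proof}
Filter by the bar degree and the dimension in the quadrant. It suffices to show that the augmented complex over each cell of level $i$ is exact, with constants independent of the cell. Surjectivity is clear, since we can put the simplices at distinct vertices.

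A cycle of this augmented complex has the form $\sum_\sigma b_\sigma\otimes\sigma$. Here the $b_\sigma$ are reduced cubical cycles in a box with at most $N_i^C$ cells, and their total multiplicity on each cell is at most $d$. We use two new coordinates in the factor of $\Omega\times\Omega$ that realizes the level.

With the first coordinate, move the $b_\sigma$ to distinct heights. The cylinders that do this have total multiplicity at most $d$. It remains to fill a single cycle $b$ with bounded multiplicity. Write $b=\partial V$ in its box, where $V$ has coefficients at most $L=N_i^C$. Put $V_h=\lfloor(1-h/L)V\rfloor$ for $0\leq h\leq L$, rounding each coefficient. The chains $V_h-V_{h+1}$ and $\partial V_h$ have bounded coefficients. Using the second coordinate,
\[
\sum_{h<L}\bigl((V_h-V_{h+1})\times\{h\}\pm\partial V_{h+1}\times[h,h+1]\bigr)
\]
is the required filling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{summation}]
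Let $\cP^0$ be the complex of sequences $(c_i)_{i\geq0}$ of finite chains, with a common compact support in $U$, such that $|c_i|\leq N_i^d$ for some $d$ and $\|c_i\|_r=O(i^{-s})$ for all $r,s$. Put $(\Delta c)_i=c_i-c_{i-1}$, where $c_{-1}=0$. The part of $\cP$ over one axis is the mapping cone of $\Delta\colon\cP^0\to\cP^0$.

Let $\cP^1$ consist of the sequences with $|c_i|\leq N_i^d$ for some $d$ and $\Delta c\in\cP^0$. Taking limits identifies $\mathcal F=\cP^1/\cP^0$ with a complex of rapid chains. If $\log N_i/\log i$ tends to zero slowly enough, then $\mathcal F$ contains $W$ and the $Z_l$: truncate them after $N_i$ terms.

The complex $\mathcal F$ is quasi-isomorphic to the cone of $\cP^0\subset\cP^1$, which maps by $(1,\Delta)$ to the cone of $\Delta$. Using Lemma \ref{spread} and \eqref{realize}, each axis now gives a homomorphism
\[
S_x,\ S_y\colon H_k(\mathcal F)\to H_k(\widehat G).
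\]
A finite cycle is placed at the identity vertex, so both homomorphisms send it to its own class.

The inclusions of the two axes into $\cP$ are chain homotopic. The homotopy sends vertex $i$ to the path on which the larger coordinate equals $i$, and an edge to the region between two such paths. Therefore $S_x=S_y$.

The map $S_x$ only uses $\Lambda\times1$, which commutes with $\id\times\phi$. So $S_x$ is equivariant for $\id\times\phi$. This element lies in $\widehat G$ and hence acts trivially on $H_k(\widehat G)$. Likewise $S_y$ is invariant under $\phi\times\id$. Applying $S_x=S_y$ to the given identity proves the proposition.
\end{proof}

\section{Making a cycle smaller}\label{reduce}

Choose compressible fields $Y_1,Y_2$ supported in $[-5,5]$ that equal $\partial_y$ and $e^y\partial_y$ on $[-4,4]$. A \emph{shear} is the time one map of one of the fields
\[
f(x)Y_1(y),\qquad f(x)Y_2(y),\qquad f(y)Y_1(x),
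\]
where $f$ is supported in $[-4,4]$ and $|f|\leq1/2$. The $C^r$-norms of $f$ and of the shear are comparable. For each of the three types there is a diffeomorphism $\phi_l$, of the form allowed in Proposition \ref{summation}, such that conjugation by $\phi_l$ replaces $f$ by $f/2$. So a shear $s$ of type $l$ satisfies
\begin{equation}\label{compress}
\|\phi_l^ks\phi_l^{-k}\|_r\leq C_r2^{-k}\|s\|_r\qquad(k\geq0).
\end{equation}

\begin{prop}\label{step}
Given $\gamma,M\geq1$, there are constants $M_1,C,n_0$, and for each $n\geq n_0$ constants $\ep_0>0$ and $C_r$, with the following property. Let $0<\ep\leq\ep_0$, $\theta=\ep^{-\gamma/\sqrt n}$, $1\leq\rho\leq2$ and $N\geq1$. Let $y$ be a chain supported in $Q(\rho)$ with
\[
\|y\|_0\leq\ep,\qquad\|y\|_n\leq\theta^{n/2},\qquad|y|\leq N .
\]
\begin{enumerate}
\item[(a)] If $y$ is a $2$-cycle, then $y=\partial w+y'$.
\item[(b)] If $y$ is a $3$-chain with $\|\partial y\|_0\leq\ep^{M_1}$ and $|\gv(y)|\leq N\ep^{M_1}$, then
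\[
y=\partial w+y'+\sum_\alpha P(s_\alpha,m_\alpha),
\]
where the $s_\alpha$ are shears and the $m_\alpha$ are $2$-cycles.
\end{enumerate}
These data satisfy the following.
\begin{enumerate}
\item[(i)] $\|y'\|_0,\|m_\alpha\|_0\leq\ep^M$ and $\|w\|_0,\|s_\alpha\|_0\leq\ep^{1/10}$.
\item[(ii)] All of them have $C^r$-norm at most $C_r\ep^{-C}(\|y\|_r+\theta^r)$, for every $r$.
\item[(iii)] $|w|+|y'|+\sum|m_\alpha|\leq N\theta^C$.
\item[(iv)] All of them are supported in $Q(6)$. The chains $y'$ and $m_\alpha$, and in case \textup{(a)} also $w$, are supported in $Q(\rho+C\theta^{-1/2})$.
\end{enumerate}
\end{prop}

\subsection{Families}
To carry these estimates through spectral sequences, we treat all inputs at once. Fix $\gamma$. Consider a set $\mathfrak I$ of indices, each carrying numbers $n,\ep,N,\rho$ as above and a nonnegative sequence $(\mu_r)$ with $\mu_n\leq\theta^{n/2}$. A \emph{family} assigns an object to each index. We only consider germs of families: they need only be defined, and statements about them need only hold, on some set of the form $\{n\geq n_0,\ \ep\leq\ep_0(n)\}$.

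In this section $C$ denotes constants independent of the index, $C_r$ denotes constants depending only on $r$ and $n$, and $\beta$ denotes constants in $[1/2,1)$. For any fixed $c>0$, $r$ and $M$ we have
\begin{equation}\label{germ}
\max(C_r,C_n,\log(1/\ep))\leq\theta\leq\ep^{-c},\qquad\theta^{-cn}\leq\ep^M .
\end{equation}

\begin{defn}
Let $a>0$. A family of diffeomorphisms has \emph{order $a$} if it is supported in $Q(\rho+C\theta^{-1/2})$ and, for some $a'>a$ and some choice of the constants,
\[
\|g\|_0\leq\ep^{a'},\qquad\|g\|_r\leq C_r\ep^{-C}(\mu_r+\theta^{\beta r})\quad\text{for all }r .
\]
A family of diffeomorphisms or tensors is \emph{regular of order $a$} if it satisfies the same support condition and $\|u\|_r\leq C_r\ep^{a'}\theta^{\beta r}$ for all $r$.
\end{defn}

The strict inequality $a'>a$ absorbs factors $\theta^C$. By \eqref{interp} with $s=n$, a family of order $a$ satisfies $\|g\|_r\leq\ep^{a''}$ for each fixed $r$ and some $a''>a$.

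Let $\mathcal S$ be the category of families of nonempty sets of cardinality at most that of $\bR$, with germs of families of maps as morphisms. For $X\in\mathcal S$, let $G^a(X)$ consist of the families of maps $X\to G$ that have order $a$ uniformly on $X$. By \eqref{tame} this is a presheaf of groups, and $G^M$ is normal in $G^a$ for $M>a$. Regular vector fields of order $a$ similarly form a presheaf of Lie algebras $\fg^a$, and $[\fg^a,\fg^b]\subset\fg^{a+b}$. Lemma \ref{perfect} with $\eta=\theta^{-1/2}$ shows that
\begin{equation}\label{H1}
H_1(G^{2M}(X))\to H_1(G^M(X))\quad\text{is zero.}
\end{equation}

Let $\mathcal O(X)$ be the group of families of elements of $\bZ[X]$ of length at most $N\theta^C$ for some $C$. This is a covariant functor of $X$. For a presheaf $F$ of abelian groups or of chain complexes, put
\[
\bH_*(F)=\mathrm{Tor}^{\mathcal S}_*(F,\mathcal O).
\]
The free abelian presheaf on a filtered union of representable presheaves is flat. This applies to $(G^a)^p$, whose representable pieces are obtained by fixing the constants. Hence $\bH_*(C_*(G^a))$ is the homology of the complex $\mathcal C^a$ of families of chains of length at most $N\theta^C$ whose entries have order $a$ uniformly.

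A system $(A_M)$ with maps $A_{M'}\to A_M$ for $M'\geq M$ is \emph{pro-zero} if for each $M$ one of these maps vanishes. A \emph{pro-isomorphism} is a map with pro-zero kernel and cokernel. In every case below, $M'$ can be chosen independently of $\mathfrak I$ and $X$.

\subsection{The nilpotent quotients}
Let $\cV_q^b$ consist of the families $\omega\in\cV_q(\bR^2)$ such that $\omega/N$ is regular of order $b$.

\begin{lem}\label{linear}
Let $q\geq1$. As $M$ varies, the system $\bH_s\bigl(\bigwedge^q_\bQ(\fg^a/\fg^M)\bigr)$ is pro-zero for $s>0$. For $s=0$, summation of tensors is a pro-isomorphism to $\cV_q^{qa}/\cV_q^M$.
\end{lem}

\begin{proof}
\emph{Step 1: lattices.} Let $E$ be a family of finite sets with $|E|\leq\theta^C$. Let $D_E$ be the presheaf of maps to $\bZ^E$ with entries bounded by a power of $\theta$.

The bar resolution and the cubical resolution of the group $\bZ^E$ have contractions given respectively by coning and by retracting one coordinate at a time. In each degree these contractions are polynomially bounded in $|E|$ and the size of the entries. So are the comparison maps and homotopies built from them by induction on the degree. Therefore $\bH_t(C_*(D_E))$ is the group of families in $\bigwedge^t\bZ^E$ of length at most $N\theta^C$.

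Consider the spectral sequence
\[
\bH_s\bigl(\textstyle\bigwedge^tD_E\bigr)\otimes\bQ\Longrightarrow\bH_{s+t}(C_*(D_E))\otimes\bQ .
\]
Doubling in $D_E$ acts by $2^t$ on the left and by $2^{s+t}$ on the right. So the sequence degenerates and is concentrated in $s=0$. A tensor product is a summand of an exterior power of a direct sum. We conclude that $\bH_*(D_{E_1}\otimes\dots\otimes D_{E_q})\otimes\bQ$ equals $\mathcal O(E_1\times\dots\times E_q)\otimes\bQ$, placed in degree zero.

\emph{Step 2: real numbers.} Let $\fr^a$ be the presheaf of maps to $\bR^E$ bounded by $\ep^{a'}$ for some $a'>a$. Say that exponents $t$ have order $a$ if $\ep^C\leq2^{-t}\leq\ep^{a'}$ for some $C$ and some $a'>a$. Let $D^a$ be the presheaf of polynomials in $T$ whose exponents have order $a$ and whose coefficients are elements of $\bZ^E$ bounded by $\theta^C$. It is a filtered union of presheaves as in Step 1. Evaluation at $T=1/2$ gives an exact sequence
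\begin{equation}\label{binary}
0\to D^a/D^M\xrightarrow{1-2T}D^a/D^M\to\fr^a/\fr^M\to0 .
\end{equation}
Surjectivity is binary expansion, and injectivity is seen on the lowest term. For exactness in the middle, note that the power series $f/(1-2T)$ has coefficients $2^tf(1/2)-\sum_{s>t}2^{t-s}f_s$. If $f(1/2)\in\fr^M$, these obey the required bound until $t$ has order $M$, and we truncate there.

Let $\mathcal A$ be the group of families of polynomials in $T_1,\dots,T_q$ whose exponents all have order $a$ and whose coefficients are elements of $\bZ^{E^q}$ bounded by $N\theta^C$. By Step 1 and \eqref{binary}, $\bH_*((\fr^a/\fr^M)^{\otimes q})$ is the rational Koszul homology of $1-2T_1,\dots,1-2T_q$ on the quotient of $\mathcal A$ by the terms with some exponent of order $M$. Up to pro-isomorphism, we may instead divide by the terms whose total degree has order $M$.

On this quotient use the rationally equivalent sequence
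\[
T_q-T_{q-1},\ \dots,\ T_2-T_1,\ 1-2T_1 .
\]
Each difference is homogeneous and acts injectively, and its cokernel is obtained by identifying the two variables. The bounds are preserved, because division by the difference multiplies lengths by at most the degree, which is $O(\log(1/\ep))$. The last operator is treated as in \eqref{binary}. So the Koszul homology is concentrated in degree zero. There it consists of the families in $\bR^{E^q}$ bounded by $N\ep^{b}$ for some $b>qa$, modulo those for which one can take $b>M$.

\emph{Step 3: vector fields.} First replace the support condition by periodicity with period $10$. For a regular field or tensor with constant $\beta$, and for $\beta<\beta'<1$, the Fourier modes of frequency above $\theta^{\beta'}$ sum to a regular family of every order. So the periodic version of $\fg^a/\fg^M$ is the union, over $\beta'<1$, of the presheaves $\fr^a/\fr^M$ with $E$ the set of real modes of frequency at most $\theta^{\beta'}$. The same holds for tensors. Step 2 and antisymmetrization prove the periodic version of the lemma.

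Multiplication by a cut-off function at scale $\theta^{-1/2}$, equal to $1$ on $Q(\rho+C\theta^{-1/2})$, maps the periodic objects back to the original ones and commutes with summation. Any given class is fixed by this round trip when $C$ is large. So the lemma follows from its periodic version.
\end{proof}

\begin{lem}\label{nilpotent}
For $k\leq3$, the map $I$ of \eqref{I} induces a pro-isomorphism from $\bH_k(C_*(G^a/G^M))$ to the $k$-th homology of the complex with terms $\cV_q^{qa}/\cV_q^M$.
\end{lem}

\begin{proof}
Let $g=\id+u$ have order $a$ with constant $\beta$, and let $\beta<\beta'<1$. Mollify $u$ at scale $\theta^{-\beta'}$, using a compactly supported kernel whose moments of orders $1,\dots,n$ vanish. The result is regular of order $a$. It differs from $u$ in $C^0$ by at most $C_n\ep^{-C}\theta^{-(\beta'-\beta)n}$. By \eqref{germ}, every element of $G^a/G^M$ thus has a regular representative. By \eqref{interp}, a regular element that lies in $G^M$ is regular of order $M$.

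Consider the algebra of families of functions on $Q(3)$ with $\|f\|_r\leq C_r\theta^{C+\beta r}$. Divide it by the ideal of those satisfying this bound with an extra factor $\ep^{M'}$, $M'>M$. By Taylor's formula, regular diffeomorphisms act unipotently on the quotient, and regular fields act nilpotently. The time one map of a field acts as its exponential. The kernels of these actions are the elements of order $M$, as one sees on the coordinate functions. Successive approximation shows that every element of $G^a/G^M$ is a time one map. Hence $G^a/G^M$ is the Baker--Campbell--Hausdorff group of the nilpotent Lie algebra $\mathfrak n=\fg^a/\fg^M$. Taylor's formula also shows that straight simplices are polynomial in exponential coordinates.

Formula \eqref{I} therefore defines a map of presheaves $C_*(G^a/G^M)\to\bigwedge^{>0}_\bQ\mathfrak n$. For any nilpotent Lie algebra $\mathfrak n$ over $\bQ$, integration over an invariant system of polynomial simplices gives a quasi-isomorphism from $C_*(\exp\mathfrak n)$ to the Chevalley--Eilenberg complex in positive degrees. Indeed, any two such systems are homotopic, and the rational statement follows from Nomizu's theorem \cite{Nom54} by passing to the limit over finitely generated subgroups. The homology of a uniquely divisible nilpotent group is already rational in positive degrees. Now apply Lemma \ref{linear}.
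\end{proof}

\subsection{Lifting from the nilpotent quotient}

\begin{proof}[Proof of Proposition \ref{step}]
We may increase $M$. Let $M_1$ be large in terms of $M$. Take for $\mathfrak I$ the set of all tuples $(n,\ep,N,\rho,y)$ satisfying the hypotheses of (a), or of (b), and put $\mu_r=\|y\|_r$. A statement about germs of families then gives the uniform constants that we want. The tautological family $y$ lies in $\mathcal C_k^{9/10}$, where $k=2$ or $3$.

\emph{Step 1: $y$ vanishes in the nilpotent quotient.} Replace the entries of $y$ by regular ones, congruent modulo order $M_1$, and apply $I$. This gives $\omega\in\cV_k^{9k/10}$ with $\partial\omega\in\cV_{k-1}^{M_1-1}$. If $k=3$, the Lipschitz property of $\gv$ gives $|\gv(\omega)|\leq CN\ep^{M_1}$.

After a dilation by $\theta^\beta$, Lemma \ref{lie} says that a cycle in $\cV_q^b$ bounds in $\cV_{q+1}^b$ for $q\leq3$, provided that $\gv=0$ when $q=3$. Apply this first to $\partial\omega$, and then subtract a combination of $\zeta_1,\zeta_2$ if $k=3$. This changes $\omega$ by an element of $\cV_k^{M_1-1}$ into a cycle to which the lemma applies. That cycle bounds in $\cV_{k+1}^{9k/10}\subset\cV_{k+1}^{(k+1)/2}$.

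Put $\overline G=G^{1/2}/G^{M'}$. By Lemma \ref{nilpotent}, the class of $y$ vanishes in $\bH_k(C_*(\overline G))$, where $M'$ is as large as we wish if $M_1$ is large.

\emph{Step 2: the kernel consists of prisms.} Define $\mathcal Q^{M'}$ by the exact sequence
\[
0\to\mathcal Q^{M'}\to C_*(G^{1/2})/C_*(G^{M'})\to C_*(\overline G)\to0 .
\]
By Step 1, the class of $y$ in $H_k(\mathcal C^{1/2}/\mathcal C^{M'})$ comes from $\bH_k(\mathcal Q^{M'})$. For each $X$, the Serre spectral sequence relative to the fiber, with its bottom row removed, reads
\[
E^2_{p,q}=H_p\bigl(\mathrm B\overline G,*\,;H_q(G^{M'})\bigr)\Longrightarrow H_{p+q}(\mathcal Q^{M'}),\qquad p,q\geq1 .
\]
The row $q=1$ is pro-zero by \eqref{H1}. So the homology presheaves of $\mathcal Q^{M'}$ are pro-zero in degrees at most $2$, and hence so is $\bH_2(\mathcal Q^{M'})$. This proves (a), with $w\in\mathcal C^{1/2}$ and $y'\in\mathcal C^M$.

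The term $E^2_{1,2}$ is generated by the classes $[g]\otimes[m]$, where $g\in G^{1/2}(X)$ and $m$ is a $2$-cycle of $G^{M'}(X)$. Such a class is represented by the cycle $P(g,m)$ of $\mathcal Q^{M'}$. Moreover $\bH_0(H_3(\mathcal Q^{M'}))\to\bH_3(\mathcal Q^{M'})$ is a pro-isomorphism. So for $M'$ large, in case (b) we obtain
\[
y=\partial w+y'+\sum_\alpha P(g_\alpha,m_\alpha).
\]
Here $w\in\mathcal C^{1/2}$ and $y'\in\mathcal C^M$, the $g_\alpha$ have order $1/2$, and the $m_\alpha$ are cycles of order $M$ with $\sum|m_\alpha|\leq N\theta^C$.

\emph{Step 3: replacing $g_\alpha$ by shears.} Fix one pair $(g,m)$; all estimates will be uniform. We claim that there is a product $s$ of at most $\theta^C$ shears, satisfying the regular estimates of order $1/4$, such that $gs^{-1}$ moves the points of $Q(5/2)$ by at most $\ep^{M+1}$. To prove this we may replace $g$ by a regular approximation.

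Suppose that a product $s$ has been found for which the displacement $V$ of $gs^{-1}$ satisfies the regular estimates of order $b$ on a square between $Q(5/2)$ and $Q(3)$. We start with $s=\id$, $b=1/2$ and the square $Q(3)$. Write $X_H=H_y\partial_x-H_x\partial_y$. Solving $e^y\partial_xH_2=-\operatorname{div}V$ and then using the Poincar\'e lemma, we get
\[
V=X_{H_1}+e^yX_{H_2}
\]
on this square, with $H_1,H_2$ of order $b$. Cut them off and truncate their Fourier series. On a slightly smaller square, and up to an error of every order, each becomes a sum of at most $\theta^C$ products $f(x)h(y)$ with factors of order $b/2$. On $Q(4)$ we have
\[
[f(x)Y_1(y),h(y)Y_1(x)]=X_{fh},\qquad[f(x)Y_2(y),h(y)Y_1(x)]=e^yX_{fh}.
\]
So a product $s'$ of commutators of shears has displacement $V$ up to order $3b/2$. Replacing $s$ by $s's$ improves $b$ to $3b/2$ on a smaller square. Boundedly many repetitions prove the claim.

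The partial products of $s$ are controlled by \eqref{tame}, and they move points by less than $\theta^{-1/2}$. Hence the conjugates of $m$ by them still have order $M$. Cutting off the displacement of $gs^{-1}$ at scale $\theta^{-1/2}$ gives $g=g''g's$. Here $g'$ has order $M$, and $g''$ is the identity within distance $\theta^{-1/2}$ of the support of $g'sm$.

The element $g''$ satisfies the norm estimates of order $1/4$. Apply Lemma \ref{perfect} to it with $\eta=\theta^{-1/2}/2\ell$. This writes $g''$ as a product of $\ell$ commutators of elements that satisfy the norm estimates of order $1/8$ and commute with the entries of $g'sm$.

Now expand $P(g,m)$ by \eqref{additive}. The commutators contribute a boundary. The term $P(g',sm)$ has order $M$, and we add it to $y'$. The remaining terms are prisms of shears over conjugates of $m$. We add the chains supplied by \eqref{additive} to $w$. They satisfy (i), (ii) and (iv), and the total length is multiplied by at most $\theta^C$. This proves (b).
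\end{proof}

\section{The iteration}\label{iterate}

\begin{proof}[Proof of Theorem \ref{main}]
Take a class in $H_3(G)$ with $\gv=0$. We show that a representative $z$ satisfies the hypothesis of Proposition \ref{summation}.

A \emph{state} with parameters $(n,\ep,N,\rho,(\mu_r))$ consists of a $3$-chain $y$ and finitely many pairs $(s_\alpha,m_\alpha)$ of a $C^{r_1}$-small shear and a $2$-cycle, subject to the following conditions.
\begin{itemize}
\item The chain $y+\sum P(s_\alpha,m_\alpha)$ is a cycle with $\gv=0$.
\item $\|y\|_0,\|m_\alpha\|_0\leq\ep$ and $|y|+\sum|m_\alpha|\leq N$.
\item The $C^r$-norms of $y$, $m_\alpha$ and $s_\alpha$ are at most $\mu_r$, and $\mu_n\leq\ep^{-\sqrt n}$.
\item The chain $y$ is supported in $Q(\rho)$, and $m_\alpha$ is supported in some $Q(\rho_\alpha)$ with $1\le\rho_\alpha\leq\rho-\|s_\alpha\|_0$.
\end{itemize}
Fix a large $n$. By Section \ref{recall}, we can begin with $y=z$, no pairs, $\rho=1$ and $\ep$ as small as we like.

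\emph{One step.} Let $M_1$ be the constant of Proposition \ref{step} for $\gamma=66$ and $M=110$. First apply part (a) to each $m_\alpha$, with $\gamma=2$ and $M=\max(10,M_1)$. This gives $m_\alpha=\partial w_\alpha+m_\alpha'$. Put
\[
\tilde y=y+\sum(s_\alpha-1)w_\alpha .
\]
Then $\tilde y+\sum P(s_\alpha,m_\alpha')$ differs from the old cycle by $\partial\sum P(s_\alpha,w_\alpha)$, so it is a cycle with $\gv=0$. For $n$ large and $\ep$ small we have $\|\tilde y\|_0\leq\ep^{1/11}$ and $\|\tilde y\|_n\leq\ep^{-3\sqrt n}$. We also have $\partial\tilde y=\sum(1-s_\alpha)m'_\alpha$, and \eqref{gvprism} and \eqref{interp} give $|\gv(\tilde y)|\leq\ep^{M_1/2}\sum|m'_\alpha|$. So part (b) applies to $\tilde y$, with $\ep^{1/11}$ in place of $\ep$, and with $\gamma=66$ and $M=110$. It gives
\begin{equation}\label{onestep}
y+\sum_{\text{old}}(s_\alpha-1)w_\alpha=\partial W+y'+\sum_{\text{new}}P(s_\alpha,m'_\alpha).
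\end{equation}
The chain $y'$, together with the old and new pairs $(s_\alpha,m_\alpha')$, is a state with parameters
\begin{align*}
\ep'&=\ep^{10},&\mu_r'&=C_r\ep^{-C}\bigl(\mu_r+\ep^{-6r/\sqrt n}\bigr),\\
N'&=N\ep^{-C/\sqrt n},&\rho'&=\rho+C\ep^{1/\sqrt n}.
\end{align*}
Here $C$ is independent of $n$. So for $n$ large and $\ep\leq\ep_0(n)$ we have $\mu_n'\leq\ep^{-7\sqrt n}$, which is better than required. By \eqref{interp}, every chain and shear created in this step satisfies
\begin{equation}\label{created}
\|\cdot\|_r\leq\ep^{1/200}\qquad\text{for }r\leq n^{1/3}.
\end{equation}
In particular $\gv$ is defined on all the chains used.

\emph{Increasing $n$.} Repeat the step, and write $\ep_i,N_i,\dots$ for the successive parameters. While $n$ is kept fixed, the numbers $x_i=\log\mu_{n+1}^{(i)}/\log(1/\ep_i)$ eventually satisfy
\[
x_{i+1}\leq\tfrac1{10}\bigl(C+1+\max(x_i,7\sqrt n)\bigr).
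\]
Hence eventually $x_i\leq\sqrt n$ and $\ep_i\leq\ep_0(n+1)$, and we may replace $n$ by $n+1$. We thus arrange that $n_i\to\infty$. We do this so slowly that $C\ep_i^{1/\sqrt{n_i}}\leq2^{-i-1}$ for all $i$, which keeps $\rho_i\leq2$. Since $n_i\to\infty$,
\begin{equation}\label{few}
\log N_i=o(\log(1/\ep_i)).
\end{equation}

\emph{Passing to the limit.} Suppose that the pair $\alpha$ first occurs in state $b=b(\alpha)$. For $i\geq b$ we have $m_{\alpha,i}=\partial w_{\alpha,i}+m_{\alpha,i+1}$. By \eqref{created} and \eqref{few}, the sum of all the chains created in the iteration is rapid. Hence
\[
u_{\alpha,i}=P(s_\alpha,m_{\alpha,i})-(s_\alpha-1)\sum_{j\geq i}w_{\alpha,j}
\]
is a rapid cycle, and $u_{\alpha,i}-u_{\alpha,i+1}=-\partial P(s_\alpha,w_{\alpha,i})$. Summing \eqref{onestep} gives
\begin{equation}\label{limit}
z=\partial\sum_iW_i+\sum_\alpha u_{\alpha,b(\alpha)}.
\end{equation}

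The sum $\sum_iP(s_\alpha,w_{\alpha,i})$ need not be rapid, because every simplex in it contains the same entry $s_\alpha$. We correct this by compressing the shear. Choose nondecreasing integers $k_i\geq0$ with
\[
\frac{k_i}{\log(1/\ep_i)}\to0,\qquad\frac{k_i}{i+\log N_{i+2}}\to\infty,
\]
which is possible by \eqref{few}. Let $\phi$ be the diffeomorphism $\phi_l$ belonging to the type of $s_\alpha$. Put $k_{\alpha,b-1}=0$, and $k_{\alpha,i}=k_i$ for $i\geq b$. Telescoping gives
\begin{equation}\label{telescope}
u_{\alpha,b}=(1-\phi)\sum_{i\geq b}\ \sum_{k_{\alpha,i-1}\leq k<k_i}\phi^ku_{\alpha,i}\ -\ \partial\sum_{i\geq b}\phi^{k_i}P(s_\alpha,w_{\alpha,i}).
\end{equation}

We check that these sums are rapid, even after summing over $\alpha$. Group their simplices by the index $i$ of the chain $m_{\alpha,i}$ or $w_{\alpha,i}$ from which they come. The $i$-th group has at most $C(1+k_i)N_{i+1}$ simplices. For fixed $r$ and large $i$, every entry in this group has $C^r$-norm $O(2^{-k_{i-1}})$. For the shears this follows from \eqref{compress}, together with \eqref{created} when $i=b$. The other entries have norm at most $C_r^{k_i+1}\ep_{i-1}^{1/200}$, which is smaller still. The second condition on $k_i$ now gives rapidity.

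Equations \eqref{limit} and \eqref{telescope} put $z$ in the form required by Proposition \ref{summation}. So $z$ vanishes in $H_3(\widehat G)$, and hence in $H_5(\FG)$.

For a class in $H_2(G)$, take a small representative $z$ and run the same iteration with $y=0$ and the single pair $(\id,z)$. It shows that $z$ is the boundary of a rapid chain. So $z$ vanishes in $H_4(\FG)$.

By \eqref{MT} we conclude first that $H_2(G)=0$, so that $\FG$ is $4$-connected, and then that $\gv$ is injective on $H_3(G)\cong\pi_5(\FG)$. Finally, the Serre spectral sequence of $\nu$ gives an exact sequence
\begin{equation}\label{serre}
H_6(\BG)\to H_6(\mathrm{BSO}(2))\xrightarrow{\ \tau\ }H_5(\FG)\to H_5(\BG)\to0 .
\end{equation}
So the surjectivity of $\gv$ on $\pi_5(\FG)=H_5(\FG)$ follows from Rasmussen's theorem.
\end{proof}

\section{Characteristic classes of flat surface bundles}\label{classes}

\begin{proof}[Proof of Theorem \ref{euler}]
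Since $\FG$ is $4$-connected, the only obstruction to a section over $\CP^3$ is $\tau[\CP^3]$, with $\tau$ as in \eqref{serre}. This class dies in $H_5(\BG)$, where $\gv$ is defined. So it has $\gv=0$, and it vanishes by Theorem \ref{main}.

An oriented $2$-plane bundle on a $6$-manifold is classified by a map to $\CP^3$. It is therefore the normal bundle of a Haefliger structure. By Thurston's theorem \cite{Thu74b}, a plane field of codimension at least $2$ whose normal bundle has this property is homotopic to a foliation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Let $F$ be the homotopy fiber of $\BDiff^\delta(\Sigma)\to\BDiff(\Sigma)$. By the Mather--Thurston theorem, $F$ has the homology of the space of sections of a bundle over $\Sigma$ with fiber $\FG$. By Theorem \ref{main}, this section space is $2$-connected, and its $\pi_3$ is $H^2(\Sigma;\pi_5(\FG))\cong\bR^2$. Thus $H_1(F)=H_2(F)=0$, and the fiber integrals of the Godbillon--Vey classes give an isomorphism $H_3(F)\to\bR^2$.

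These fiber integrals are defined on $\BDiff^\delta(\Sigma)$. So $H_3(F)\to H_3(\BDiff^\delta(\Sigma))$ is split injective. The theorem now follows from the Serre spectral sequence, since the only differential that could affect the stated degrees has target $H_0(\BDiff(\Sigma);H_3(F))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
The classes $\kappa_i$ with $i\geq3$ lie in the kernel by \cite{Mor87}. By \cite[Theorem 0.4]{Nar17}, in the stated range we may replace $\BDiff^\delta(\Sigma)$ by $\Omega^\infty_0\mathrm{MT}\nu$, where $\mathrm{MT}\nu$ is the Thom spectrum of the negative of the normal bundle over $\BG$. Under the Thom isomorphism, $\kappa_1$ and $\kappa_2$ correspond to $e^2$ and $e^3$, which are rationally nonzero by Theorem \ref{euler}. So the infinite loop map
\[
(\kappa_1,\kappa_2)\colon\Omega_0^\infty\mathrm{MT}\nu\to K(\bQ,2)\times K(\bQ,4)
\]
is surjective on rational homotopy groups. It therefore has a section after rationalization, and $\kappa_1,\kappa_2$ are algebraically independent.
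\end{proof}

\subsection{Discussion about area preserving holonomy}
Our argument does not apply to the groups $\mathrm{Symp}^\delta(\Sigma)$ studied in \cite{Nar16}. Lemma \ref{perfect} uses dilations, and Section \ref{sums} shrinks boxes to make room for more simplices. Neither operation preserves area. Theorem \ref{surfaces} shows that if $\kappa_2$ vanishes for those groups, then the reason must involve the invariant area form.

\begin{problem}
Decide whether $e^3$ is nonzero in $H^6(\mathrm B\Gamma_2^{\mathrm{vol}};\bQ)$.
\end{problem}

\begin{thebibliography}{Thu74b}

\bibitem[BS77]{BS77} R.~Bott and G.~Segal. The cohomology of the vector fields on a manifold. \emph{Topology}, 16:285--298, 1977.

\bibitem[CT08]{CT08} G.~Corti\~nas and A.~Thom. Comparison between algebraic and topological $K$-theory of locally convex algebras. \emph{Adv. Math.}, 218:266--307, 2008.

\bibitem[EE69]{EE69} C.~J. Earle and J.~Eells. A fibre bundle description of Teichm\"uller theory. \emph{J. Differential Geom.}, 3:19--43, 1969.

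\bibitem[Eps84]{Eps84} D.~B.~A. Epstein. Commutators of $C^\infty$-diffeomorphisms. \emph{Comment. Math. Helv.}, 59:111--122, 1984.

\bibitem[Fuk86]{Fuk86} D.~B. Fuks. \emph{Cohomology of infinite-dimensional Lie algebras}. Consultants Bureau, 1986.

\bibitem[Hae76]{Hae76} A.~Haefliger. Sur la cohomologie de l'alg\`ebre de Lie des champs de vecteurs. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 9:503--532, 1976.

\bibitem[Ham82]{Ham82} R.~S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.}, 7:65--222, 1982.

\bibitem[Hur03]{Hur03} S.~Hurder. Foliation geometry/topology problem set. 2003.

\bibitem[Hur23]{Hur23} S.~Hurder. Characteristic classes for flat $\Diff(M)$-foliations. arXiv:2311.09160.

\bibitem[KM05]{KM05} D.~Kotschick and S.~Morita. Signatures of foliated surface bundles and the symplectomorphism groups of surfaces. \emph{Topology}, 44:131--149, 2005.

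\bibitem[Mat74]{Mat74} J.~N. Mather. Commutators of diffeomorphisms. \emph{Comment. Math. Helv.}, 49:512--528, 1974.

\bibitem[Mat11]{Mat11} J.~N. Mather. On the homology of Haefliger's classifying space. In \emph{Differential topology}, C.I.M.E. Summer Schools, pages 71--116. Springer, 2011.

\bibitem[Mor87]{Mor87} S.~Morita. Characteristic classes of surface bundles. \emph{Invent. Math.}, 90:551--577, 1987.

\bibitem[Nar16]{Nar16} S.~Nariman. On the moduli space of flat symplectic surface bundles. arXiv:1612.00043.

\bibitem[Nar17]{Nar17} S.~Nariman. Stable homology of surface diffeomorphism groups made discrete. \emph{Geom. Topol.}, 21:3047--3092, 2017. Numbering as in arXiv:1506.00033.

\bibitem[Nar22]{Nar22} S.~Nariman. On flat manifold bundles and the connectivity of Haefliger's classifying spaces. arXiv:2202.00052.

\bibitem[Nom54]{Nom54} K.~Nomizu. On the cohomology of compact homogeneous spaces of nilpotent Lie groups. \emph{Ann. of Math.}, 59:531--538, 1954.

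\bibitem[Ras80]{Ras80} O.~H. Rasmussen. Continuous variation of foliations in codimension two. \emph{Topology}, 19:335--349, 1980.

\bibitem[Sma59]{Sma59} S.~Smale. Diffeomorphisms of the $2$-sphere. \emph{Proc. Amer. Math. Soc.}, 10:621--626, 1959.

\bibitem[Thu74a]{Thu74a} W.~Thurston. Foliations and groups of diffeomorphisms. \emph{Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\bibitem[Thu74b]{Thu74b} W.~Thurston. The theory of foliations of codimension greater than one. \emph{Comment. Math. Helv.}, 49:214--231, 1974.

\bibitem[Tr\`e67]{Tre67} F.~Tr\`eves. \emph{Topological vector spaces, distributions and kernels}. Academic Press, 1967.

\bibitem[Tsu84]{Tsu84} T.~Tsuboi. $\Gamma_1$-structures avec une seule feuille. \emph{Ast\'erisque}, 116:222--234, 1984.

\bibitem[Tsu85]{Tsu85} T.~Tsuboi. On the homology of classifying spaces for foliated products. \emph{Adv. Stud. Pure Math.}, 5:37--120, 1985.

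\bibitem[Tsu89]{Tsu89} T.~Tsuboi. On the foliated products of class $C^1$. \emph{Ann. of Math.}, 130:227--271, 1989.

\end{thebibliography}
\end{document}
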